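\documentclass[a4paper,UKenglish,cleveref,autoref]{lipics-v2019}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator*{\prob}{\mathbf{Pr}}
\DeclareMathOperator*{\EE}{\mathbb{E}}

\title{Optimal Dimension Reduction in \texorpdfstring{$\ell_1$}{l1} for Planar Metrics}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\keywords{Dimension reduction, Manhattan metric, planar metrics, treewidth, martingales}
\nolinenumbers
\hideLIPIcs

\begin{document}
\maketitle

\begin{abstract}
The Manhattan metric has no analogue of the Johnson--Lindenstrauss Lemma: Brinkman and Charikar found $n$-point planar metrics in $\ell_1$ that need $n^{\Omega(1/D^2)}$ dimensions at distortion $D$.
A matching upper bound was proved for series-parallel graphs in 2007.
We prove one for every minor-closed family that embeds into $\ell_1$, once $D$ is at least of order $(\log\log n)^{3/2}$.
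Precisely, if the metric of an $n$-vertex weighted graph excluding a fixed minor embeds into $\ell_1$ with distortion $\beta$, then for every $k\ge\log^{25}n$ it embeds into $\ell_1^k$ with distortion
$O\big(\beta(\sqrt{\log n/\log k}+(\log\log n)^{3/2})\big)$.
Recent preprints show that $\beta=O(1)$ for planar graphs and for graphs of bounded treewidth. With them, the worst-case distortion of these classes in $\ell_1^k$ is $\Theta(\sqrt{\log n/\log k})$ for all $\log^{25}n\le k\le n^{1/(\log\log n)^3}$.
Each coordinate of our embedding starts as a linear function and is perturbed from coarse scales to fine ones, in such a way that its slopes form a positive martingale.
\end{abstract}

\section{Introduction}

Many algorithms for high-dimensional data, those for proximity search in particular, begin by mapping the input to a space with fewer coordinates. In Euclidean space this is almost free, by the Johnson--Lindenstrauss Lemma~\cite{JL84}. In $\ell_1$ it is expensive, and the standard examples which show this are not complicated point clouds: they are planar graphs. It is natural to ask for the exact price on such inputs.

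\begin{definition}[Distortion]
A metric space $(X,d)$ embeds into $\ell_1^k$ with distortion $D$ if some $f:X\to\RR^k$ satisfies $d(x,y)\le\|f(x)-f(y)\|_1\le D\cdot d(x,y)$ for all $x,y\in X$. The least such $D$ is denoted by $c_1^k(X)$, and $c_1(X)=\min_k c_1^k(X)$ for finite $X$.
\end{definition}

Throughout, $X$ has $n$ points and logarithms are in base $2$. The metric of a connected graph with positive edge lengths is its shortest-path metric.

\subparagraph{Previous work.}
Brinkman and Charikar~\cite{BC05} proved that the diamond graphs, which are series-parallel and have $c_1=O(1)$~\cite{GNRS04}, satisfy
\begin{equation}\label{eq:lower}
c_1^k(X)=\Omega\Big(\sqrt{\log n/\log k}\Big)\qquad\text{for all }k\ge2 .
\end{equation}
In other words, distortion $D$ requires dimension $n^{\Omega(1/D^2)}$. Shorter proofs appear in~\cite{LN04,Reg13}, and the bound persists for the Laakso graphs, which are planar and doubling~\cite{LMN05}.

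One response is to ask for less. Indyk~\cite{I06} preserves only what is needed to locate a near neighbor of a query, and Indyk and Naor~\cite{IN07} formalized guarantees of this kind. Emiris, Margonis and Psarros~\cite{EMP19}, whose paper is our starting point, obtain them for doubling subsets of $\ell_1$, and cite the Laakso graphs as the obstacle to preserving all distances.

If all distances must be preserved, the published upper bounds lie at two extremes; see~\cite{Naor18} for a survey. Dimension $O(n/\eps^2)$ gives distortion $1+\eps$ for every subset of $\ell_1$~\cite{NR13}. Dimension $O(\log n)$ gives distortion $O(\sqrt{\log n})$, by way of Euclidean space. The latter is due to Rao~\cite{Rao99} for minor-free metrics, and to Chang, Naor and Ren~\cite{CNR24} for subsets of $\ell_1$. A recent preprint obtains dimension $n^{o(1)}$ in $\ell_p$ for fixed $1<p<\infty$~\cite{OAIp}, which~\eqref{eq:lower} forbids at $p=1$.

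The closest earlier result is that of Brinkman, Karagiozova and Lee~\cite{BKL07}, who showed that dimension $n^{O(1/D^2)}$ suffices for series-parallel graphs, that is, for treewidth two. For planar graphs even $c_1(X)=O(1)$ was a long-standing conjecture~\cite{GNRS04}. Proofs of it, and of its analogue for bounded treewidth, appeared in two recent preprints~\cite{OAIplanar,OAItw}.

\subparagraph{Contribution.}
We show that~\eqref{eq:lower} is the only cost of lowering the dimension of a minor-free metric, outside a narrow range of small distortions. Let $k\ge\log^{25}n$.
\begin{enumerate}\itemsep0.6em
\item In Theorem~\ref{thm:graphs}, we prove that the metric $X$ of an $n$-vertex graph excluding a fixed minor satisfies
\[
c_1^k(X)=O\Big(c_1(X)\cdot\Big(\sqrt{\log n/\log k}+(\log\log n)^{3/2}\Big)\Big).
\]
For a graph of arbitrary treewidth $t$, the same holds with $\log\log n\cdot\sqrt{\log (t\log n)}$ as the second summand.

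\item In Corollary~\ref{cor:planar}, we deduce that for planar metrics, and for metrics of bounded treewidth, the dimension needed for distortion $D$ is
\[
n^{\Theta(1/D^2)}\qquad\text{whenever}\qquad C(\log\log n)^{3/2}\le D\le\sqrt{\log n/\log\log n},
\]
where $C$ is a constant. This corollary is the only place where we use~\cite{OAIplanar,OAItw}.
\end{enumerate}
Both follow from Theorem~\ref{thm:main}, which concerns any metric whose distances can be routed through short lists of hubs.

\subparagraph{Techniques.}
It is enough to find one random real function on $X$ whose increments are comparable to the distances in expectation, and never much larger. Independent copies of it then serve as coordinates.

We write the $\ell_1$ metric as a weighted Hamming metric with weights $w$, and start from the linear function $\sum_i w_ix_i$. Its slopes are as small as possible, but cancellation makes it useless for most pairs. We then go down the scales and add perturbations with random signs. Each perturbation is piecewise affine, and its slopes are at most half of the current weights. On each piece the function is therefore again linear, with new positive weights whose mean is $w$, and the procedure can be repeated there. Since the weights are positive martingales, the expected stretch of a pair does not accumulate over the scales. If every pair receives a perturbation of relative size $\sigma$, the second moment of the weights grows only to $n^{O(\sigma^2)}$. This is the source of the exponent $1/D^2$.

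The perturbations need slope $\sigma\sqrt g$ at places where the number of points grows by a factor $2^g$ within one scale. The weights stay positive only if $g$ is not too large, and a planar metric can have $g$ of order $\log n$. Moreover, the reweighted metric need not be planar. We get around this with the low-treedepth embedding of Cohen-Addad, Le, Pilipczuk and Pilipczuk~\cite{CLPP23}, which builds on Talwar's portals~\cite{Tal04}. It gives each point a polylogarithmic list of hubs. Only these hubs compete for the point, whatever the weights are, which caps $g$ at $O(\log\log n)$.

Several ingredients come from earlier work. Random real Lipschitz maps, built recursively, underlie~\cite{BKL07}. The factor $\sqrt g$ is the phenomenon discovered by Arora, Rao and Vazirani~\cite{ARV09}, of which we give a short direct proof in the form that we need. Charging scales to the local growth of balls follows~\cite{FRT04,KLMN05,Lee05,CNR24}. We also use the exponential radii of~\cite{Bar96}, the exponential shifts of~\cite{MPX13}, and averaging over random partitions as in~\cite{LN05}.

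\subparagraph{Implications.}
In dimension $\log^{25}n$, planar metrics have worst-case distortion $\Theta(\sqrt{\log n/\log\log n})$. This is asymptotically better than what any embedding through Euclidean space can achieve. Also, the $\ell_1$ and $\ell_p$ norms on $\RR^k$ agree up to a constant when $k=\lceil2^{1/(p-1)}\rceil$. Hence planar metrics embed into $\ell_p$ with distortion $O(\sqrt{(p-1)\log n})$ for $(\log\log n)^3/\log n\le p-1\le1/(25\log\log n)$, which matches the lower bound of~\cite{LN04}.

\subparagraph{Organization.}
Section~\ref{Sprelim} reduces the problem to constructing one random function on a set of polynomial aspect ratio. Section~\ref{Stools} builds the perturbations. Section~\ref{Shub} runs the martingale and proves the general theorem, and Section~\ref{Sgraphs} applies it to graphs. We end with the questions that remain.

\section{Preliminaries}\label{Sprelim}

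The letters $c,C$ denote positive universal constants, which may change between occurrences. We assume that $n$ exceeds a suitable constant; this is harmless, as every $n$-point metric embeds into the line with distortion $O(n)$. When a pair $x,y$ is under discussion, $\Delta F$ stands for $F(x)-F(y)$. We write $t_+=\max(t,0)$, and $\clip_b(t)$ is the point of $[-b,b]$ nearest to $t$. Balls are closed. The \emph{aspect ratio} of a metric is its largest distance divided by its smallest positive distance.

For a finite set $I$, \emph{weights} are vectors $w\in(0,\infty)^I$. For $x,y\in\{0,1\}^I$ let
\[
d_w(x,y)=\sum_{i}w_i|x_i-y_i|,\qquad L_w(x)=\sum_i w_ix_i .
\]
Every finite subset of $\ell_1$ is isometric to a subset of some $(\{0,1\}^I,d_w)$~\cite{DL97}. By Bourgain's theorem~\cite{Bou85}, $c_1(X)=O(\log n)$ for every $X$.

\begin{definition}[Hub system]
A \emph{hub system} of length $\tau$ on a finite set $Y$ assigns to each $x\in Y$ a list of at most $\tau$ points of $Y$. The list of $x$ contains $x$, and all lists begin with the same point. The \emph{common hubs} of $x$ and $y$ are the entries of the longest common prefix of their lists. For a metric $d$ on $Y$, let
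\[
\rho_d(x,y)=\min\{d(x,z)+d(z,y): z\text{ is a common hub of }x\text{ and }y\}.
\]
We abbreviate $\rho_{d_w}$ to $\rho_w$.
\end{definition}

\begin{definition}[Coordinate]
A random function $F:X\to\RR$ is a \emph{$(K,\gamma)$-coordinate} if it is always $K$-Lipschitz and $\gamma\, d(x,y)\le\EE|\Delta F|\le d(x,y)$ for all $x,y\in X$.
\end{definition}

\begin{lemma}\label{lem:sample}
If $X$ has a $(K,\gamma)$-coordinate, then $c_1^k(X)\le3/\gamma$ for every $k\ge C(K/\gamma)\log n$.
\end{lemma}
\begin{proof}
Take $k$ independent copies. For a fixed pair, the variables $|\Delta F|/d(x,y)$ lie in $[0,K]$ and have mean at least $\gamma$. By Chernoff's bound, their average is between $1/2$ and $3/2$ times that mean, except with probability $2e^{-ck\gamma/K}<n^{-2}$. A union bound finishes the proof.
\end{proof}

The next two lemmas rely on the following standard random partition.

\begin{theorem}[\cite{CKR04,FRT04}]\label{thm:ckr}
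For every metric space $(Y,d)$ with at most $n$ points and every $r>0$, there is a random map $p_r:Y\to Y$ with $d(x,p_r(x))\le r$ for all $x$, such that whenever $d(x,y)\le r/8$,
\[
\prob[p_r(x)\ne p_r(y)]\le\frac{C\,d(x,y)}{r}\log\frac{|B(x,2r)|}{|B(x,r/4)|}.
\]
In particular, this probability is at most $C\log n\cdot d(x,y)/r$ for all pairs.
\end{theorem}

First, rare large increments can be removed.

\begin{lemma}\label{lem:trunc}
Let $(Y,d)$ have at most $n$ points and aspect ratio at most $n^{14}$. Suppose that a random $F:Y\to\RR$ satisfies $\EE\big(|\Delta F|-Kd(x,y)\big)_+\le\eps\,d(x,y)$ for all pairs. Then there is a random function $F'$ that is always $O(K\log^2n)$-Lipschitz and satisfies $\EE|\Delta F'-\Delta F|\le C\eps\log^2n\cdot d(x,y)$ for all pairs.
\end{lemma}
\begin{proof}
Scale the least distance to $2$, and take $m=O(\log n)$ with $2^m$ at least the diameter. For $0\le j<m$ let $\pi_j=p_{2^j}$, independent of $F$, and let $\pi_m$ be a constant map. Then $\pi_0$ is the identity and $d(\pi_jx,\pi_{j+1}x)\le3\cdot2^j$. Define
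\[
F'(x)=\sum_{j=0}^{m-1}\EE_{\pi}\Big[\clip_{3K2^j}\big(F(\pi_jx)-F(\pi_{j+1}x)\big)\Big].
\]
Without clipping, the sum would be $F(x)$ minus a constant. The $j$-th expressions in brackets for $x$ and $y$ coincide unless $\pi_j$ or $\pi_{j+1}$ separates the pair, which has probability $O(\log n)\,d(x,y)/2^j$. Each expression is at most $3K2^j$ in absolute value. For fixed $\pi$, its clipping error has expected absolute value at most $3\eps2^j$. Summing over $j$ gives both claims.
\end{proof}

Second, the aspect ratio may be assumed to be polynomial.

\begin{lemma}\label{lem:aspect}
Let $1\le K\le n$ and $\gamma\ge1/n$. If every subset of $X$ with aspect ratio at most $n^{14}$ has a $(K,\gamma)$-coordinate, then $X$ has a $(CK,c\gamma)$-coordinate.
\end{lemma}
\begin{proof}
Let $M=\lceil3\log n\rceil$ and $R_j=2^{Mj}$. Consider the finitely many integers $j$ such that some distance lies in $(R_{j-1},R_j]$. For each of them, let $N_j$ be a maximal subset of $X$ with pairwise distances above $R_{j-3}$, and let $q_j$ map every point to a nearest point of $N_j$. Let $\phi_j=q_j\circ p_r$, where $r$ is uniform among the $M$ powers of two in $[R_{j-3},R_{j-2})$. It moves points by at most $2r\le R_{j-2}$.

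Join points at distance at most $R_{j+1}$. The connected components are preserved by $q_j$ and $\phi_j$. The part of $N_j$ inside a component has aspect ratio at most $n2^{4M}\le n^{14}$, so it has a $(K,\gamma)$-coordinate. Together these define $F_j:N_j\to\RR$. Put
\[
\bar F_j(x)=\EE_{\phi_j}F_j(\phi_jx),\qquad
h_j(x)=\mathrm{dist}\big(\bar F_j(x)+u_j,\,R_{j+1}\mathbb Z\big),\qquad F=\sum_j\pm h_j,
\]
with independent uniform $u_j\in[0,R_{j+1}]$ and independent random signs. Fix a pair at distance $s$.

The indices with $R_{j+1}<s$ contribute at most $\sum R_{j+1}/2\le s$ to $|\Delta F|$. For the other indices the pair lies in one component. Hence $|\Delta h_j|\le Ke_j$ and $\EE|\Delta h_j|\le e_j$, where $e_j=\EE d(\phi_jx,\phi_jy)$. Radii $r<8s$ occur for only $O(1)$ of these indices, and they give $d(\phi_jx,\phi_jy)\le33s$. For $r\ge8s$, this distance is at most $5r$, and it vanishes unless $p_r$ separates the pair. By Theorem~\ref{thm:ckr}, such radii contribute at most
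\[
\frac{Cs}{M}\sum_r\log\frac{|B(x,2r)|}{|B(x,r/4)|}\le\frac{3Cs\log n}{M}
\]
to $\sum e_j$. Thus $|\Delta F|\le CKs$ and $\EE|\Delta F|\le Cs$.

Now let $s\in(R_{j-1},R_j]$. Comparing $\bar F_j$ with $F_j\circ q_j$ gives $\EE|\Delta\bar F_j|\ge\gamma s/2-4R_{j-2}\ge\gamma s/4$. Moreover $|\Delta\bar F_j|\le2Ks\le R_{j+1}/4$, so $|\Delta h_j|=|\Delta\bar F_j|$ with probability at least $1/2$ over $u_j$. Because of the signs, $\EE|\Delta F|\ge\EE|\Delta h_j|\ge\gamma s/8$. Dividing $F$ by a constant completes the proof.
\end{proof}

\section{Random functions on weighted cubes}\label{Stools}

In this section $Q\subseteq Y\subseteq\{0,1\}^I$ with $|Y|\le n$, and all distances are measured by $d_w$ for fixed weights $w$.

The first lemma gives a Lipschitz function that separates far points. It is a maximum of cones with Gaussian heights. A cone is pushed down near the entries that precede it in a list, so that nearby points with a common prefix see the same cones.

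\begin{lemma}\label{lem:bump}
Let $a>0$, $g\ge1$ and $U\subseteq Q$, and let each $x\in Q$ have a finite list of points of $Y$. Suppose that the list of every $x\in U$ has an entry within distance $a/4$ of $x$, and at most $4^g$ entries within distance $2a$ of $x$. Then there is a random $G:Q\to[0,5a/4]$ such that:
\begin{enumerate}
\item $G(x)=0$ if $d_w(x,U)\ge a/32$;
\item $|\Delta G|\le57\,d_w(x,y)$ if the lists of $x$ and $y$ are equal, or if a common prefix of them has an entry within distance $a/8$ of both points;
\item $\EE|\Delta G|\ge ca/\sqrt g$ if $x\in U$ and $d_w(x,y)\ge16a$.
\end{enumerate}
\end{lemma}
\begin{proof}
The kernel $e^{-d_w(x,y)/a}$ is positive semidefinite, since it equals $\EE\prod_i\xi_i^{x_i+y_i}$ for independent signs $\xi_i$ with means $e^{-w_i/a}$. Let $Z$ be a centered Gaussian field on $Y$ with this covariance, and let $\eta=a/(16\sqrt g)$. For a point $x$ with list $z_1,z_2,\dots$, define
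\[
T_j(x)=a+\clip_{a/4}\big(\eta Z(z_j)\big)-d_w(x,z_j)-16\Big(\frac a4-\min_{i<j}d_w(x,z_i)\Big)_+ ,
\]
where the last term is absent for $j=1$. Let
\[
M(x)=\max\big(0,\max_jT_j(x)\big),\qquad\chi(x)=\big(1-32\,d_w(x,U)/a\big)_+,\qquad G=\chi M .
\]
The range of $G$ and the first claim are clear.

If $d_w(x,z_i)\le a/8$, then $T_j(x)\le5a/4-2a<0$ for all $j>i$. In either case of the second claim, $M(x)$ and $M(y)$ are therefore maxima of the same $17$-Lipschitz functions. Thus $|\Delta G|\le(17+\frac54\cdot32)\,d_w(x,y)$.

For the third claim, put $t=Z(x)$ and write $Z(z)=t\,e^{-d_w(x,z)/a}+Z'(z)$. The field $Z'$ is independent of $t$, and its variances are at most $1$. With probability at least $1-2\cdot4^ge^{-9g/2}>0.9$, we have $|Z'(z)|\le3\sqrt g$ for all entries $z$ of the list of $x$ within distance $2a$ of $x$. Fix such a $Z'$ and let $t$ range over $[-1,1]$. Then $|Z(z)|\le4\sqrt g$ for these entries, so none of them is clipped.

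The first entry within distance $a/4$ of $x$ has $T_j(x)\ge a/2$. Entries at distance at least $5a/4$ have $T_j(x)\le0$. Hence $G(x)=M(x)$ is a maximum of affine functions of $t$ with slopes at least $\eta e^{-5/4}$. Similarly, $G(y)$ depends only on entries within distance $5a/4$ of $y$. These are farther than $14a$ from $x$, so $G(y)$ is $\eta e^{-14}$-Lipschitz in $t$. It follows that $\Delta G$ increases at rate at least $\eta/4$ on $[-1,1]$. Then $|\Delta G|\ge\eta/8$ on $[-1,-1/2]$ or on $[1/2,1]$, and $\EE|\Delta G|\ge c\eta$.
\end{proof}

The second lemma makes a Lipschitz function piecewise affine, without increasing its slopes.

\begin{lemma}\label{lem:affine}
Let $W\subseteq Y$, let $f:W\to\RR$ be $\Lambda$-Lipschitz, and let $\delta>0$. There are a random $\Lambda$-Lipschitz function $\tilde f\ge f$ on $W$ and a random map $v:W\to W$ such that:
\begin{enumerate}
\item $\EE[\tilde f(x)-f(x)]\le\Lambda\delta(1+\ln n)$ for all $x$;
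\item $\prob[v(x)\ne v(y)]\le2d_w(x,y)/\delta$ for all $x,y$;
\item for each $u\in W$, the function $\tilde f(x)-\Lambda\sum_iw_i(2u_i-1)x_i$ is constant on $v^{-1}(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take independent exponential variables $E_u$ of mean one, and let
\[
\tilde f(x)=\max_{u\in W}\big(f(u)+\Lambda\delta E_u-\Lambda\,d_w(x,u)\big),
\]
with $v(x)$ a maximizer. Then $f\le\tilde f\le f+\Lambda\delta\max_uE_u$, which gives the first claim. Fix $u$ and condition on the other variables. The point $u$ wins at $x$ when $E_u$ exceeds some threshold $b$. If $E_u>b+2d_w(x,y)/\delta$, then it also wins at $y$. Since $\prob[E_u>b+s]\ge e^{-s}\prob[E_u>b]$ for $s\ge0$, the second claim follows. The third holds because $|x_i-u_i|=u_i+(1-2u_i)x_i$ on the cube.
\end{proof}

The third lemma groups points that have a common hub nearby.

\begin{lemma}\label{lem:cells}
Given a hub system of length $\tau$ on $Y$ and $r>0$, there is a random partition of $Q$ into \emph{cells} with two properties. For each cell, the lists of its points share a prefix whose last entry is within distance $r$ of all of them. Any two points $x,y$ lie in different cells with probability at most $4\ln(2\tau)\,\rho_w(x,y)/r$.
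\end{lemma}
\begin{proof}
Let $b=\ln(2\tau)$. Let $E_1,\dots,E_\tau$ be independent, with density proportional to $e^{-s}$ on $[0,b]$, and put $r_j=(1+E_j/b)\,r/2$. A point $x$ with list $z_1,z_2,\dots$ is \emph{captured} at position $j$ if $d_w(x,z_j)\le r_j$. Its cell is labelled by the prefix ending at the first such position. This position exists because $x$ is in its own list.

If $\rho_w(x,y)>r/2$, the probability bound is trivial. Otherwise both points are captured within their common prefix. They are separated only if, at the first position where one is captured, the other is not. On $[0,b]$ the density of $E_j$ at $s$ equals $\prob[E_j\ge s]+1/(2\tau-1)$. So the probability that position $j$ captures exactly one point is at most
\[
\frac{2b\,d_w(x,y)}{r}\Big(\prob[\text{position $j$ captures at least one}]+\frac1{2\tau-1}\Big).
\]
Multiply by the probability that no earlier position captures either point, and sum over $j$. The total is at most $4b\,d_w(x,y)/r$.
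\end{proof}

\section{Hub-based dimension reduction}\label{Shub}

Let $Y\subseteq\{0,1\}^I$ have at most $n$ points and a hub system of length $\tau\le n$. Fix
\begin{equation}\label{eq:params}
\ell=\lceil20\log\log n\rceil,\qquad P=2^\ell\ge\log^{20}n,\qquad0<\sigma\le\frac1{600\,\ell\sqrt{\log2\tau}} .
\end{equation}
We first describe one step of the construction. It serves $\ell$ consecutive scales and leaves a function that is linear on small pieces.

\begin{lemma}\label{lem:step}
Let $Q\subseteq Y$, let $w$ be weights, and let $S>0$. There are a random function $\Psi:Q\to\RR$, a random partition of $Q$, and random weights $w'$ for each part, with the following properties. Here $x,y\in Q$, the part containing $x$ is $Q(x)$, and its weights are $w'(x)$.
\begin{enumerate}
\item[(a)] On each part, $L_w+\Psi-L_{w'}$ is constant, and $w/2\le w'\le3w/2$.
\item[(b)] $\EE\Psi(x)=0$, $\EE|\Psi(x)|\le S$, $\EE w'(x)=w$, and for all $i\in I$,
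\[
\EE\Big[w'_i(x)^2\,\big(P|Q|/|Q(x)|\big)^{-C\sigma^2}\Big]\le w_i^2 .
\]
\item[(c)] $\prob[Q(x)\ne Q(y)]\le P^{13/4}\rho_w(x,y)/S$.
\item[(d)] $\EE\big(|\Delta\Psi|-\rho_w(x,y)/2\big)_+\le P^{-3/4}\rho_w(x,y)$.
\item[(e)] If $32S/P<d_w(x,y)\le32S$, then $\EE|u+\Delta\Psi|\ge c\sigma\,d_w(x,y)$ for every real $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Balls are taken in $(Q,d_w)$. Let $a$ range over the $\ell$ values $S,S/2,\dots,2S/P$. Let $g$ range over $1,2,4,\dots,g^*$, where $g^*$ is the least power of two that is at least $\log2\tau$. Put $\Lambda_g=57\sigma\sqrt g$. By~\eqref{eq:params},
\begin{equation}\label{eq:slopes}
\sum_{a,g}\Lambda_g\le200\,\ell\sigma\sqrt{g^*}\le1/2 .
\end{equation}

\subparagraph{Perturbations.}
Define the growth
\[
\Gamma(x,a)=1+\log\frac{|B(x,5a)|}{|B(x,a/8)|}.
\]
Let $U_{a,g}=\{x:g\le\Gamma(x,a)<2g\}$ for $g<g^*$, and $U_{a,g^*}=\{x:\Gamma(x,a)\ge g^*\}$. For each $a$ these sets partition $Q$. We apply Lemma~\ref{lem:bump} to each $U_{a,g}$, with the following lists.

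For $g=g^*$ we use the hub lists. They qualify because they contain the point itself and have at most $\tau\le4^{g^*}$ entries.

For $g<g^*$ all points receive the same list: a maximal subset of $U_{a,g}$ with pairwise distances above $a/4$. Every $x\in U_{a,g}$ has an entry within distance $a/4$. For the entries $z$ within distance $2a$ of $x$, the balls $B(z,a/8)$ are disjoint subsets of $B(x,3a)$, and
\[
|B(z,a/8)|\ge4^{-g}|B(z,5a)|\ge4^{-g}|B(x,3a)| .
\]
So there are at most $4^g$ such entries.

Let $f_{a,g}$ be $\sigma\sqrt g$ times the resulting function. Then $0\le f_{a,g}\le\Lambda_ga$, and
\begin{equation}\label{eq:hublip}
|\Delta f_{a,g}|\le\Lambda_g\,\rho_w(x,y)\qquad\text{for all }x,y\in Q .
\end{equation}
Indeed, if $\rho_w(x,y)\le a/8$ this follows from the second claim of Lemma~\ref{lem:bump}. Otherwise it follows from the range $[0,5a/4]$ in that lemma.

\subparagraph{Pieces and new weights.}
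Independently, partition $Q$ into cells by Lemma~\ref{lem:cells} with $r=S/P^2$. Note that $2r\le a/32$ for all $a$. By the second claim of Lemma~\ref{lem:bump}, each $f_{a,g}$ is $\Lambda_g$-Lipschitz on each cell.

Call $(a,g)$ \emph{active} on a cell if some point of the cell is at distance less than $a/32$ from $U_{a,g}$. If $(a,g)$ is not active, then $f_{a,g}$ vanishes on the cell, and we set $\tilde f_{a,g}=0$ there. If it is active, we obtain $\tilde f_{a,g}$ and $v_{a,g}$ on the cell from Lemma~\ref{lem:affine}, with $\delta=S/P^3$. Two points belong to the same part if they lie in the same cell and all active maps $v_{a,g}$ agree on them. Only now we draw independent uniform signs $\xi_{a,g}$, and define
\[
\Psi=\sum_{a,g}\xi_{a,g}\tilde f_{a,g},\qquad
w'_i(x)=w_i\Big(1+\sum_{(a,g)\text{ active}}\xi_{a,g}\Lambda_g\big(2v_{a,g}(x)_i-1\big)\Big),
\]
where activity refers to the cell of $x$. Property (a) follows from~\eqref{eq:slopes} and the third claim of Lemma~\ref{lem:affine}.

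\subparagraph{Moments.}
The signs give the two identities in (b). Also $\EE\tilde f_{a,g}(x)\le\Lambda_g(a+\delta(1+\ln n))\le2\Lambda_gS$, so $\EE|\Psi(x)|\le S$.

Given everything but the signs, $w'_i(x)^2$ has mean $w_i^2(1+V)$, where $V$ is the sum of $\Lambda_g^2$ over the active pairs. If $(a,g)$ is active, then $x$ is within distance $a/16$ of some $u\in U_{a,g}$. Hence
\[
g\le\Gamma(u,a)\le1+\log\frac{|B(x,8a)|}{|B(x,a/16)|}.
\]
For fixed $a$, the active values of $g$ are distinct powers of two, so their sum is at most twice this bound. The sum of the bounds over $a$ telescopes, and $Q(x)\subseteq B(x,2r)\subseteq B(x,a/16)$ for every $a$. Therefore
\[
V\le2\cdot57^2\sigma^2\big(\ell+7\log(|Q|/|Q(x)|)\big).
\]
As $Q(x)$ does not depend on the signs, the inequality $1+V\le e^V$ proves (b).

\subparagraph{Pairs.}
Write $\rho=\rho_w(x,y)\ge d_w(x,y)$. The cells separate the pair with probability at most $4\ln(2n)P^2\rho/S$. Each of the $O((\log\log n)^2)$ maps $v_{a,g}$ separates it with probability at most $2P^3\rho/S$. This proves (c).

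If $x$ and $y$ share a cell, then $|\Delta\Psi|\le\rho/2$ by~\eqref{eq:slopes}. If they do not, then~\eqref{eq:hublip} shows that $|\Delta\Psi|$ exceeds $\rho/2$ by at most the sum of all the errors $\tilde f_{a,g}-f_{a,g}$ at $x$ and at $y$. Given the cells, this sum has mean at most $\delta(1+\ln n)$. So the left side of (d) is at most $4\ln(2n)(1+\ln n)\rho/P\le P^{-3/4}\rho$.

For (e), choose $a$ with $16a<d_w(x,y)\le32a$, and then $g$ with $x\in U_{a,g}$. Averaging over $\xi_{a,g}$ alone gives
\[
\EE|u+\Delta\Psi|\ge\EE|\Delta\tilde f_{a,g}|\ge c\sigma a-2\Lambda_g\delta(1+\ln n).
\]
The last term is $o(\sigma a)$, because $\delta\le a/P^2$ and $g=O(\log n)$.
\end{proof}

We now iterate this step. A step must be followed by a gap in the scales. We place the gaps at random, so that no pair can be relied upon to fall into one.

\begin{lemma}\label{lem:process}
Let $w_0$ be weights such that $(Y,d_{w_0})$ has aspect ratio at most $n^{15}$. There is a random $F:Y\to\RR$ with the following properties for every pair $x\ne y$, where $\rho=\rho_{w_0}(x,y)$.
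\begin{enumerate}
\item $|\Delta F|\le A+B$ for nonnegative random variables with
\[
\EE A\le3\rho,\qquad\EE A^2\le9n^{C\sigma^2}\rho^2,\qquad\EE B\le\rho/\sqrt P .
\]
\item $\EE|\Delta F|\ge c\sigma\big(d_{w_0}(x,y)-\rho/P\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scale the distances to lie in $[1,n^{15}]$, and let $N=\lceil20\log n/\ell\rceil$. At time $t$ we have a scale $S_t$, a function $F_t$, and a partition of $Y$ into clusters. Each cluster has weights $w$ such that $F_t-L_w$ is constant on it. We start with $S_0=P^6n^{15}$, with $F_0=L_{w_0}$, and with a single cluster. For $t=0,\dots,N-1$ we toss a fair coin.
\begin{itemize}
\item On tails, we set $S_{t+1}=S_t/P$ and change nothing else.
\item On heads, we apply Lemma~\ref{lem:step} to each cluster, with its weights and with $S=S_t$. We add $\Psi$ to $F_t$, take the parts with their new weights as clusters, and set $S_{t+1}=S_t/P^4$.
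\end{itemize}
The invariant is kept by (a). The output is $F=F_N$.

Let $Q_t(x)$ be the cluster of $x$ at time $t$, and let $w_t(x)$ be its weights. By (b), both $F_t(x)$ and $w_t(x)$ are martingales, and
\[
w_{t,i}(x)^2\big(P^t|Y|/|Q_t(x)|\big)^{-C\sigma^2}
\]
is a supermartingale. Since $P^N|Y|\le n^{22}$, every stopping time $\theta\le N$ satisfies
\begin{equation}\label{eq:second}
\EE\,w_{\theta,i}(x)^2\le n^{C\sigma^2}w_{0,i}^2 .
\end{equation}

Fix $x\neq y$, and a common hub $z$ that attains $\rho$. Put
\[
D_t=d_{w_t(x)}(x,y),\qquad R_t=d_{w_t(x)}(x,z)+d_{w_t(x)}(z,y).
\]
These are linear in $w_t(x)$ with nonnegative coefficients. So they are martingales, and in one step each is multiplied by a factor in $[1/2,3/2]$. Moreover $D_t\le\rho_{w_t(x)}(x,y)\le R_t$ and $R_0=\rho$. As long as $x$ and $y$ share a cluster, $|\Delta F_t|\le D_t$. Let $\theta$ be the first time at which they lie in different clusters, or $N$ if there is none.

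\subparagraph{Expansion.}
Let $A=3R_\theta$. Optional stopping gives $\EE A=3\rho$. Minkowski's inequality and~\eqref{eq:second} give the bound on $\EE A^2$. Let $B=(|\Delta F|-A)_+$. If the pair is never separated, then $B=0$.

Otherwise it is separated in a step from time $t$ to time $\theta=t+1$, and the coin showed heads. Since $D_t+R_t/2\le3R_\theta$,
\[
B\le\big(|\Delta F_{t+1}-\Delta F_t|-R_t/2\big)_++|F_N(x)-F_\theta(x)|+|F_N(y)-F_\theta(y)| .
\]
By (d), the first summand contributes at most $P^{-3/4}\EE R_t=P^{-3/4}\rho$ to $\EE B$ for each $t$. Given the past at time $\theta$, the other two summands have total mean at most $4S_\theta=4S_t/P^4$, by (b) and the geometric decay of the scales. Given the past at time $t$, separation in this step has probability at most $P^{13/4}R_t/S_t$, by (c). So these two summands contribute at most $4P^{-3/4}\rho$ for each $t$. Altogether $\EE B\le5NP^{-3/4}\rho\le\rho/\sqrt P$.

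\subparagraph{Contraction.}
Let $T$ be the first time with $S_t<P^5D_t$. By the choice of $S_0$ we have $T\ge1$. Since $S_t\le P^{6-t}n^{15}$ and $D_t\ge2^{-t}$, we have $T\le N-6$. Also $S_T\ge S_{T-1}/P^4\ge PD_{T-1}\ge D_T$. Hence there is $j\in\{0,\dots,5\}$ with
\[
32S_T/P^{j+1}<D_T\le32S_T/P^{j}.
\]
Suppose that $\theta>T$, so that the pair shares a cluster at time $T$. With probability at least $2^{-6}$, the next $j$ coins show tails and the following one shows heads. Then (e) applies to that step, with $u=\Delta F_T$. As $|\Delta F_t|$ is a submartingale, we obtain
\[
\EE|\Delta F|\ge c\sigma\,\EE\big[D_T\mathbf 1_{\{\theta>T\}}\big]
=c\sigma\Big(d_{w_0}(x,y)-\EE\big[D_\theta\mathbf 1_{\{\theta\le T\}}\big]\Big),
\]
where the equality is optional stopping. If $\theta=t+1\le T$, then the pair is separated in the step after time $t<T$, and $D_\theta\le\frac32D_t\le\frac32S_t/P^5$. By (c),
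\[
\EE\big[D_\theta\mathbf 1_{\{\theta\le T\}}\big]\le\sum_{t<N}\EE\Big[\frac{3S_t}{2P^5}\cdot\frac{P^{13/4}R_t}{S_t}\Big]=\frac32NP^{-7/4}\rho\le\frac\rho P .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
Let $(X,d)$ be an $n$-point metric space and let $1\le\tau\le n$. Suppose that every $Y\subseteq X$ of aspect ratio at most $n^{14}$ has a random hub system of length $\tau$ such that, for all distinct $x,y\in Y$,
\begin{equation}\label{eq:hyp}
\EE\big(\rho_d(x,y)-4d(x,y)\big)_+\le d(x,y)/\log^7n .
\end{equation}
Then for every $k\ge\log^{25}n$,
\[
c_1^k(X)\le C\,c_1(X)\Big(\sqrt{\log n/\log k}+\log\log n\cdot\sqrt{\log2\tau}\Big).
\]
\end{theorem}

\begin{proof}
We may assume $k\le n$, since the second summand dominates at $k=n$. Let $\beta=c_1(X)=O(\log n)$. Realize $X$ in a cube with weights $w_0$ such that $d/\beta\le d_{w_0}\le d$. Put
\[
\sigma=c\min\Big(\sqrt{\log k/\log n},\ \frac1{\ell\sqrt{\log2\tau}}\Big),
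\]
with $c$ so small that~\eqref{eq:params} holds and the factor $n^{C\sigma^2}$ of Lemma~\ref{lem:process} is at most $\sqrt k$. Note that $\sigma/\beta\ge c/\log^2n$.

Let $Y\subseteq X$ have aspect ratio at most $n^{14}$ under $d$, hence at most $n^{15}$ under $d_{w_0}$. Draw its hub system, and then draw $F$ from Lemma~\ref{lem:process}. Fix a pair, and abbreviate $d=d(x,y)$ and $\rho_d=\rho_d(x,y)$. We have $\rho_{w_0}(x,y)\le\rho_d$, and $\EE\rho_d\le5d$ by~\eqref{eq:hyp}. Therefore
\[
c\,\frac\sigma\beta\,d\le\EE|\Delta F|\le20d .
\]

Let $K=\sqrt k\log^7n$, and condition on the hub system. If $\rho_d\le8d$, then
\[
\EE(|\Delta F|-Kd)_+\le\frac{\EE A^2}{Kd}+\EE B\le\frac{Cd}{\log^7n}.
\]
If $\rho_d>8d$, then the same expectation is at most $4\rho_d\le8(\rho_d-4d)$. By~\eqref{eq:hyp}, Lemma~\ref{lem:trunc} applies with $\eps=C/\log^7n$. It changes the expected increment by $O(d/\log^5n)$, which is $o(\sigma d/\beta)$.

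After division by a constant, we have a $(C\sqrt k\log^9n,\ c\sigma/\beta)$-coordinate on $Y$. By Lemma~\ref{lem:aspect}, $X$ has such a coordinate too, with other constants. Lemma~\ref{lem:sample} gives distortion $O(\beta/\sigma)$ in any dimension at least $C\sqrt k\log^{12}n$. This quantity is at most $k$, because $k\ge\log^{25}n$.
\end{proof}

\section{Dimension reduction for planar and minor-free graphs}\label{Sgraphs}

A graph $H$ has \emph{treedepth} at most $\tau$ if there is a rooted forest on its vertices, with at most $\tau$ vertices on each root-to-leaf path, such that every edge of $H$ joins a vertex to one of its ancestors. A graph with $n$ vertices and treewidth $t\ge1$ has treedepth $O(t\log n)$. We count each vertex among its own ancestors.

\begin{lemma}\label{lem:treedepth}
Let $(Y,d)$ be a finite metric space, identified with a set of vertices of a weighted graph $H$ of treedepth at most $\tau$. If $d\le d_H<\infty$ on $Y$, then $Y$ has a hub system of length $\tau$ with $\rho_d\le2d_H$.
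\end{lemma}
\begin{proof}
Every path of $H$ contains a vertex that is an ancestor of all its vertices. In particular, $Y$ lies in one tree of the forest. For each vertex $v$, fix a point $\pi(v)\in Y$ that is $d_H$-nearest to $v$. The list of $x$ consists of the points $\pi(v)$, as $v$ runs from the root down to $x$. It ends with $\pi(x)=x$.

A shortest path of $H$ from $x$ to $y$ contains a common ancestor $v$ of both. Then $z=\pi(v)$ is a common hub, and $d_H(v,z)\le d_H(x,y)/2$. So $d(x,z)+d(z,y)\le d_H(x,y)+2d_H(v,z)\le2d_H(x,y)$.
\end{proof}

We use the following case of the main theorem of~\cite{CLPP23}.

\begin{theorem}[Thm 1.1, \cite{CLPP23}]\label{thm:clpp}
Fix a graph $J$. Let $G$ be a connected weighted $J$-minor-free graph on $n$ vertices whose metric has aspect ratio at most $n^{16}$, and let $1/n\le\eps\le1$. Then there is a random weighted graph $H$ of treedepth $O_J(\eps^{-1}\log^{13}n)$, containing a copy of $V(G)$, such that for all $x,y\in V(G)$, we always have $d_H(x,y)\ge d_G(x,y)$, and $\EE\,d_H(x,y)\le(1+\eps)\,d_G(x,y)$.
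\end{theorem}

\begin{theorem}\label{thm:graphs}
Let $(X,d)$ be the metric of a connected weighted graph $G$ on $n$ vertices, and let $k\ge\log^{25}n$. If $G$ excludes a fixed minor $J$, then
\[
c_1^k(X)=O_J\Big(c_1(X)\Big(\sqrt{\log n/\log k}+(\log\log n)^{3/2}\Big)\Big).
\]
If $G$ has treewidth $t$, then, with a universal constant,
\[
c_1^k(X)=O\Big(c_1(X)\Big(\sqrt{\log n/\log k}+\log\log n\cdot\sqrt{\log(t\log n)}\Big)\Big).
\]
\end{theorem}

\begin{proof}
For the second claim, Lemma~\ref{lem:treedepth} with $H=G$ gives every $Y\subseteq X$ a hub system of length $\min(n,O(t\log n))$ with $\rho_d\le2d$. Theorem~\ref{thm:main} applies.

For the first claim, we may assume that $n$ is large in terms of $J$. Let $Y\subseteq X$ have least distance $s$ and diameter $s'\le n^{14}s$. Raise all edge lengths below $s/n$ to $s/n$, and lower all edge lengths above $s'$ to $s'$. The new metric $d'$ has aspect ratio at most $n^{16}$ on $V(G)$. On $Y$ it satisfies $d\le d'\le2d$: a path through a lowered edge still has length at least $s'$, and a shortest path grows by at most $s$.

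Apply Theorem~\ref{thm:clpp} to $d'$ with $\eps=1/(4\log^7n)$, and then Lemma~\ref{lem:treedepth}. We get a random hub system on $Y$ of length $\tau=O_J(\log^{20}n)$ with $\rho_d\le2d_H$. For each pair,
\[
\EE(\rho_d-4d)_+\le2\EE(d_H-d')\le4\eps d=d/\log^7n .
\]
This is~\eqref{eq:hyp}, and $\log2\tau=O(\log\log n)$. Theorem~\ref{thm:main} completes the proof.
\end{proof}

The preprints~\cite{OAIplanar,OAItw} state the following. There is a universal bound on $c_1(X)$ for the metrics of finite connected planar graphs with positive edge lengths. For each $t$, there is such a bound for graphs of treewidth at most $t$. We take both statements as given.

\begin{corollary}\label{cor:planar}
Consider the class of weighted planar graphs, or the class of weighted graphs of treewidth at most a fixed $t\ge2$. For $\log^{25}n\le k\le n^{1/(\log\log n)^3}$, the largest value of $c_1^k$ over its $n$-vertex members is
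\[
\Theta\Big(\sqrt{\log n/\log k}\Big).
\]
For $C(\log\log n)^{3/2}\le D\le\sqrt{\log n/\log\log n}$, the least dimension in which all these members embed into $\ell_1$ with distortion $D$ is $n^{\Theta(1/D^2)}$. The constants depend only on the class.
\end{corollary}
\begin{proof}
In the stated range of $k$ we have $(\log\log n)^{3/2}\le\sqrt{\log n/\log k}$, so Theorem~\ref{thm:graphs} gives the upper bound. For the second statement apply that theorem with $k=\lceil n^{C'/D^2}\rceil$, where $C'\ge25$ is a large constant; then $k\ge\log^{25}n$. The lower bounds follow from~\eqref{eq:lower}, since both classes contain the diamond graphs, and we can attach pendant vertices to reach exactly $n$ vertices.
\end{proof}

\section{Conclusion}

For minor-free metrics, we have bounded the cost of passing from $\ell_1$ to $\ell_1^k$ by the Brinkman--Charikar factor plus $O((\log\log n)^{3/2})$. This determines the tradeoff between dimension and distortion for planar graphs and graphs of bounded treewidth, from polylogarithmic dimension up to $n^{1/(\log\log n)^3}$. The conjecture of~\cite{GNRS04} would extend Corollary~\ref{cor:planar} to every proper minor-closed family that contains the series-parallel graphs.

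Our result falls short of a complete answer in two ways. First, it gives nothing at constant distortion, which is covered for series-parallel graphs by~\cite{BKL07}. The term $(\log\log n)^{3/2}$ comes from~\eqref{eq:slopes}: one step serves about $\log\log n$ scales, and each scale may need a slope of order $\sigma\sqrt{\log\log n}$. Second, we do not know whether~\eqref{eq:lower} is tight for arbitrary subsets of $\ell_1$. Hubs enter our proof only at scales where the growth of balls is large. What is missing is a perturbation for such scales that keeps the weights positive and preserves their means, without the help of hubs.

\end{document}
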